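\documentclass[12pt]{article}
\usepackage{amsthm,amssymb,amsfonts,amsmath}

\makeatletter \@addtoreset{equation}{section} \makeatother

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\A{\mathfrak{A}}
\def\PP{\mathcal{P}}
\def\I{\mathcal{I}}
\def\ee{\mathbf{e}}
\def\Var{\mathrm{Var}}
\def\wQ{\widetilde{Q}}

\begin{document}

\title{On the breaking of continuous symmetries in two-dimensional projected entangled pair states}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study projected entangled pair states (PEPS) on $\Z^2$ generated by a tensor which is injective, possibly
after blocking, and prove a Mermin--Wagner theorem for them. If one infinite-volume state of the tensor is invariant
under a continuous on-site symmetry, then all of them are, and charged correlations decay at least as a power
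of the distance. We also prove that, for a charge conserving finite-range Hamiltonian and all but countably many values
of the chemical potential, a ground state which breaks the symmetry or has long-range order is never
such a PEPS. No ground state of the square lattice Heisenberg antiferromagnet of any spin is such a PEPS.
The bond dimension and the unit cell are arbitrary, and no spectral gap is assumed. The results also hold for
invertible local deformations of topologically ordered commuting projector models.
\end{abstract}

\section{Introduction}
Projected entangled pair states were introduced in \cite{VC} and have become a standard description of ground states
of two-dimensional quantum spin systems (see the review \cite{CPSV}). In contrast with their one-dimensional
counterparts, they are not confined to gapped systems. A single tensor of finite bond dimension can produce
critical correlations \cite{VWPC}, and it can break a discrete symmetry spontaneously \cite{RDS1,RDS2}. This leads to two
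questions about continuous symmetries. Can a symmetric tensor produce long-range order which breaks such a symmetry?
Can any tensor, symmetric or not, produce exactly the ground state of a superfluid or of a N\'eel antiferromagnet?

In this paper we answer both questions for injective tensors and for a wider class described below.
Let $\C^d$ be attached to each site of $\Z^2$. Denote by $\A$ the algebra of local operators and by $\tau_x$
the translations, and set
\[
|x|=\max(|x_1|,|x_2|),\qquad \Lambda_R=\{x\in\Z^2:|x|\le R\}.
\]
For a state $\omega$ on $\A$ we write $\Omega$ for the cyclic vector of its GNS representation, so that
$\omega(A)=\langle\Omega,A\Omega\rangle$, and $A\Omega=0$ means $\omega(A^*A)=0$.

Fix a hermitian $d\times d$ matrix $Q$, the charge. Let $Q_x$ be its copy at $x$, and put
\[
Q_\Lambda=\sum_{x\in\Lambda}Q_x,\qquad \delta(A)=\sum_{x\in\Z^2}[Q_x,A],\quad A\in\A.
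\]
We say that $A$ has charge $q$ if $\delta(A)=qA$, and that $A$ is neutral if $\delta(A)=0$. Every local operator is a finite sum of
operators of definite charge with the same support. A state $\omega$ is \emph{invariant} if $\omega\circ\delta=0$.
It has \emph{long-range order} if $\omega(A\tau_x(B))\not\to0$, $|x|\to\infty$, for some $A,B\in\A$, where $A$ has a non-zero charge.

A tensor of bond dimension $D$ is a linear map $T:(\C^D)^{\otimes4}\to\C^d$. The four factors, or legs, correspond to the four
edges at a site. For an edge $e$ let $\beta_e=D^{-1/2}\sum_k|k\rangle\otimes|k\rangle$ be the maximally entangled vector of its
two legs. For a finite $\Lambda\subset\Z^2$ define
\begin{equation}\label{S}
S_\Lambda=T^{\otimes\Lambda}\Big(\bigotimes_{e\subset\Lambda}\beta_e\otimes\mathcal{B}_\Lambda\Big)\subset(\C^d)^{\otimes\Lambda},
\end{equation}
where $\mathcal{B}_\Lambda$ is the whole space of the legs leaving $\Lambda$. The family $\PP(T)$ of infinite-volume PEPS consists of the states whose
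density matrix in every finite $\Lambda$ is supported on $S_\Lambda$. It contains the thermodynamic limits for all boundary
conditions, including periodic ones. The tensor is called injective if the map $T$ is injective, and normal if it becomes
injective after the sites are grouped into rectangular blocks.

Our proofs use only the following structure. We call a family of states $\PP$ \emph{admissible} if
\begin{equation}\label{P}
\PP=\{\omega:\ \alpha(h_i)\Omega=0\ \hbox{ for all }i\in I\},\qquad I=\Z^2\times\{1,\dots,m\},
\end{equation}
where
\begin{itemize}
\item[(A1)] $h_{(x,a)}=\tau_x(h_{(0,a)})$ are commuting local orthogonal projections, and exactly one state $\omega^\circ$ vanishes on all of them;
\item[(A2)] $\alpha$ is an automorphism of the algebra $\A$ which commutes with translations. It need not preserve adjoints.
\end{itemize}
We check in Subsection 2.1 that $\PP(T)$ is admissible for every injective $T$. The semi-injective PEPS of \cite{MGSC} give
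admissible families as well. Condition (A1) holds for the toric code \cite{AFH} and for every commuting projector model with local topological
order in the sense of \cite{BHM}, and $\alpha$ can be the conjugation by any periodic finite-depth circuit of invertible gates.
Grouping sites into blocks changes only the constants in the statements below, so we allow it in the definition of admissibility.
In particular, normal tensors with an arbitrary unit cell are included.

The theorem of Mermin and Wagner \cite{MW} and the power-law bounds of \cite{McS,KT} concern Gibbs states at positive temperature.
They fail for two-dimensional ground states (see e.g. \cite{KLS}). They can be transferred to a PEPS when $|\psi|^2$ is a local classical Gibbs weight,
as for the states of \cite{VWPC}, and some particular PEPS, such as the hexagonal AKLT state \cite{KLT}, have been analysed through a representation of this
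kind. For a general tensor, however, the norm is a partition function with complex weights, and this route is not available.
Recently Ma, Sarma and Xu \cite{MSX} proved a Mermin--Wagner bound for the fidelity correlator of a product state exposed to finite-depth
local noise. Their proof uses the absence of correlations outside a light cone, a property which a PEPS does not have.

The second question was studied numerically by Rader and L\"auchli \cite{RL} and by Corboz, Czarnik, Kapteijns and Tagliacozzo \cite{CCKT}.
They found that optimized PEPS for models with Goldstone modes, in particular for the Heisenberg antiferromagnet, have a finite correlation length
at each bond dimension tested. In \cite{RL} the ability of PEPS to describe such states is posed as an open question.
On the rigorous side, the symmetries of normal PEPS were characterized in \cite{PSGWC,MGPSC}, and a local equation for injective tensors
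generating exact eigenstates was found in \cite{GMSV}. These results are algebraic and give no bounds on correlations.
We do not know of an earlier proof, for general injective tensors, of any of the following three statements.

\begin{theorem}\label{thm:1}
Let $\PP$ be an admissible family, for instance $\PP(T)$ with a normal $T$. Then exactly one of the following holds.

\noindent{\rm(i)} Every $\omega\in\PP$ is invariant. Moreover, for each $q\ne0$ there are $C,\eta>0$ such that
\begin{equation}\label{decay}
|\omega(AB)|\le C\,\|A\|\,\|B\|\,(\ell/R)^{\eta}
\end{equation}
for all $\omega\in\PP$, all integers $R>\ell\ge1$, all $A$ of charge $q$ supported in $\Lambda_\ell$, and all $B\in\A$ supported outside $\Lambda_R$.

\noindent{\rm(ii)} No $\omega\in\PP$ is invariant, and there is $c>0$ such that $\Var_\omega(Q_{\Lambda_R})\ge c|\Lambda_R|$ for all $\omega\in\PP$ and all large $R$.
\end{theorem}

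If the tensor is symmetric, for example if its PEPS on large tori are eigenvectors of the total charge, then $\PP(T)$ contains an invariant state,
and we are in case (i). For a compact connected symmetry group the theorem applies to each generator. For instance, an $SU(2)$ symmetric normal PEPS
satisfies $\omega(\mathbf{S}_0\cdot\mathbf{S}_x)=O(|x|^{-\eta})$.

To state the second result, let $H=\sum_x\tau_x(\Phi)$, where $\Phi\in\A$ is self-adjoint and neutral. Denote by $H_\Lambda$ the sum of the terms
supported in $\Lambda$ and by $E_\Lambda(\mu)$ the least eigenvalue of $H_\Lambda-\mu Q_\Lambda$. The energy density
\begin{equation}\label{eps}
\varepsilon(\mu)=\lim_{R\to\infty}E_{\Lambda_R}(\mu)/|\Lambda_R|
\end{equation}
is concave, and so it is differentiable outside a countable set. As usual, $\omega$ is a ground state of $H-\mu Q$ if
\begin{equation}\label{gs}
\omega\big(A^*([H,A]-\mu\,\delta(A))\big)\ge0,\qquad A\in\A.
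\end{equation}

\begin{theorem}\label{thm:2}
Let $\varepsilon$ be differentiable at $\mu$. If an admissible family contains a ground state of $H-\mu Q$, then case {\rm(i)} of Theorem \ref{thm:1} holds.
Hence, for all $\mu$ outside a countable set which depends only on $H$ and $Q$, a ground state which is not invariant or has long-range order
is not a normal PEPS of any bond dimension.
\end{theorem}

\begin{theorem}\label{thm:3}
Let $H=\sum_{\{x,y\}}\mathbf{S}_x\cdot\mathbf{S}_y$, the sum being over the edges of $\Z^2$, be the Heisenberg antiferromagnet of spin $S\ge1/2$.
No ground state of $H$ belongs to an admissible family. In particular, no ground state is a normal PEPS.
\end{theorem}

The hypothesis of Theorem \ref{thm:2} says that the charge density does not jump at $\mu$, so it holds whenever the compressibility is finite.
It cannot be dropped, since the Heisenberg ferromagnet at $\mu=0$ has product ground states which break the symmetry.
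Theorem \ref{thm:3} does not assume N\'eel order. A periodic state of minimal energy density satisfies (\ref{gs}) (see \cite{BKR}). Therefore the variational
energy of every periodic normal PEPS for the antiferromagnet is strictly larger than the exact one. The theorems concern exact representation and
give no rate of approximation as $D\to\infty$. Tensors whose families are not admissible are not treated here.

In Section 2 we show that in an admissible family either the charge is the divergence of a local non-hermitian current, or its fluctuations are detected by a
local operator. Section 3 derives Theorem \ref{thm:1} from this alternative. Theorems \ref{thm:2} and \ref{thm:3} are proved in Sections 4 and 5.

The letters $C,c,c_1$ stand for positive constants which do not depend on the size of the boxes and may change from line to line.

\section{The local equation for the charge.}
Let $\ee_1,\ee_2$ be the unit vectors of $\Z^2$. Given numbers $\rho_x\in\C$ and local operators $J_{x,j}$, $j=1,2$, put
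\begin{equation}\label{Z}
Z_x=Q_x-\rho_x-\sum_{j=1}^2\big(J_{x,j}-J_{x-\ee_j,j}\big).
\end{equation}
We say that $\omega$ satisfies the \emph{Gauss law} if $Z_x\Omega=0$ for all $x$. The currents $J_{x,j}$ are not required to be self-adjoint.
This section is devoted to the following statement.

\begin{proposition}\label{p:alt}
For an admissible family $\PP$ at least one of the following holds.

\noindent{\rm(a)} There are $\rho\in\C$ and $J_1,J_2\in\A$ such that every $\omega\in\PP$ satisfies the Gauss law with $\rho_x=\rho$ and $J_{x,j}=\tau_x(J_j)$.

\noindent{\rm(b)} There is $W\in\A$ such that for every $\omega\in\PP$ and $x\in\Z^2$
\begin{equation}\label{W}
\tau_x(W)\Omega=0,\qquad \delta(\tau_x(W))\Omega=-\Omega.
\end{equation}
\end{proposition}

For an injective tensor, case (a) is an infinitesimal form of the relation between physical and virtual symmetries in \cite{PSGWC,MGPSC}, and it is of the same
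type as the local equation of \cite{GMSV}. The proof below is independent of these papers.

\subsection{Injective tensors}
Let $T$ be injective. Identify $(\C^D)^{\otimes4}$ with a subspace of $\C^d$, let $\Pi$ be the orthogonal projection onto it, and extend $T$ to an invertible
matrix $V$ on $\C^d$. Take as $h_i$ the projections
\[
1-\Pi_x,\quad x\in\Z^2,\qquad\hbox{and}\qquad \Pi_x\Pi_y\big(1-|\beta_e\rangle\langle\beta_e|\big),\quad e=\{x,y\}.
\]
They commute, and the only state vanishing on all of them is the product of the $\beta_e$. Let $\alpha$ be the conjugation by $\bigotimes_xV_x$.
By (\ref{S}), $S_\Lambda$ is the common kernel of the operators $\alpha(h_i)$ supported in $\Lambda$. Thus $\PP(T)$ is the family (\ref{P}).

\subsection{Operators modulo the constraints}
We return to a general admissible family. For a finite $F\subset I$ set $P_F=\prod_{i\in F}(1-h_i)$. Since $\omega^\circ(P_F)=1$, we have $P_F\ne0$.
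Vectors in the range of $\alpha(P_F)$ are annihilated by $\alpha(h_i)$, $i\in F$. Letting $F\uparrow I$ and using the compactness of the set of states, we see that $\PP$
is not empty. Define
\[
\I=\{X\in\A:\ XP_F=0\ \hbox{ for some finite }F\subset I\}.
\]
This is a translation invariant left ideal which contains all $h_i$ and does not contain $1$. We write $X\equiv Y$ if $X-Y\in\I$.
Such a relation can be multiplied from the left, and $XP_F\equiv X$ for all $X$ and $F$. If $XP_F=0$, then $X=X(1-P_F)$ is a finite sum of terms $X_ih_i$. Hence
\begin{equation}\label{transfer}
X\equiv0\quad\Longrightarrow\quad\alpha(X)\Omega=0\ \hbox{ for all }\omega\in\PP.
\end{equation}
Denote by $F(X)$ the finite set of $i$ such that the support of $h_i$ meets the support of $X$. The uniqueness in (A1) enters only through the next lemma,
whose proof is postponed to Subsection 2.4.

\begin{lemma}\label{l:scalar}
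For every $X\in\A$ and every finite $F\supset F(X)$ there is $\lambda\in\C$ such that $P_FXP_F\equiv\lambda$.
\end{lemma}

\subsection{Proof of Proposition \ref{p:alt}}
Set $\wQ_x=\alpha^{-1}(Q_x)=\tau_x(\wQ_0)$ and $F_x=F(\wQ_x)$. We split $\wQ_x$ according to the set of constraints which it violates. For a finite $\sigma\subset I$ put
\[
\wQ_x^\sigma=\Big(\prod_{i\in\sigma}h_i\Big)P_{F_x\setminus\sigma}\,\wQ_x\quad\hbox{if }\sigma\subset F_x,
\]
and $\wQ_x^\sigma=0$ otherwise. Then $\wQ_x=\sum_\sigma\wQ_x^\sigma$ and $\tau_y(\wQ_x^\sigma)=\wQ_{x+y}^{\sigma+y}$. Moreover,
\begin{equation}\label{synd}
h_i\wQ_x^\sigma\equiv\mathbf{1}_{i\in\sigma}\,\wQ_x^\sigma,\qquad i\in I.
\end{equation}
Indeed, for $i\in F_x$ this is an equality, and for $i\notin F_x$ we have $h_i\wQ_x^\sigma=\wQ_x^\sigma h_i\equiv0$.

By Lemma \ref{l:scalar}, $\wQ_0^\emptyset\equiv P_{F_0}\wQ_0P_{F_0}\equiv\rho$ for some $\rho\in\C$. For $\sigma\ne\emptyset$ the sum
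\[
Y^\sigma=\sum_{x\in\Z^2}\wQ_x^\sigma
\]
has finitely many non-zero terms. Let $\Sigma$ contain one representative of each translation class of non-empty subsets of $F_0$.
A finite non-empty set has no non-zero period. Therefore each non-empty subset of $F_0$ equals $\sigma-x$ for exactly one pair $\sigma\in\Sigma$, $x\in\Z^2$, and
\[
\wQ_0\equiv\rho+\sum_{\sigma\in\Sigma}\sum_x\tau_{-x}(\wQ_x^\sigma)
=\rho+\sum_{\sigma\in\Sigma}Y^\sigma+\sum_{\sigma\in\Sigma}\sum_x\big(\tau_{-x}(\wQ_x^\sigma)-\wQ_x^\sigma\big).
\]
Telescoping each difference along a lattice path from $0$ to $-x$, we find $\widetilde J_1,\widetilde J_2\in\A$ such that
\begin{equation}\label{decomp}
\wQ_0\equiv\rho+\sum_{\sigma\in\Sigma}Y^\sigma+\sum_{j=1}^2\big(\widetilde J_j-\tau_{-\ee_j}(\widetilde J_j)\big).
\end{equation}
If $Y^\sigma\equiv0$ for all $\sigma\in\Sigma$, then the translates of (\ref{decomp}) and (\ref{transfer}) give (a) with $J_j=\alpha(\widetilde J_j)$.

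Assume now that $Y=Y^\sigma\notin\I$ for some $\sigma\in\Sigma$. Let $G$ be the union of the finitely many $F_x$ which contain $\sigma$, and let
\[
E=\Big(\prod_{i\in\sigma}h_i\Big)P_{G\setminus\sigma}.
\]
By (\ref{synd}), $E\wQ_x^\sigma\equiv\wQ_x^\sigma$. If $\sigma'\subset F_x$ and $\sigma'\ne\sigma$, then $E\wQ_x^{\sigma'}\equiv0$. Indeed, either there is $i\in\sigma\setminus\sigma'$,
and we use the factor $h_i$ of $E$, or $\sigma\subsetneq\sigma'\subset G$, and we use the factor $1-h_i$ with $i\in\sigma'\setminus\sigma$. Thus, for all large boxes $\Lambda$,
\begin{equation}\label{EQ}
E\,\wQ_\Lambda\equiv Y,\qquad \wQ_\Lambda=\sum_{x\in\Lambda}\wQ_x.
\end{equation}
Take $F=F(Y)$. Lemma \ref{l:scalar} gives $P_FY^*YP_F\equiv\lambda$. If $\lambda$ were zero, we would have $P_{F'}Y^*YP_{F'}=0$ for some $F'\supset F$, i.e. $Y\in\I$.
So $\lambda\ne0$, and we can define
\[
\widetilde W=\lambda^{-1}P_FY^*E.
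\]
Since $E=Eh_i$ for $i\in\sigma$, we have $\widetilde W\equiv0$. Together with (\ref{EQ}) this yields
\[
[\widetilde W,\wQ_\Lambda]\equiv\widetilde W\wQ_\Lambda\equiv\lambda^{-1}P_FY^*Y\equiv\lambda^{-1}P_FY^*YP_F\equiv1 .
\]
Translating these relations and applying (\ref{transfer}), we get (b) with $W=\alpha(\widetilde W)$. \hfill$\Box$

\subsection{Proof of Lemma \ref{l:scalar}}
By linearity we can assume that $X=X^*$. The operator $N=P_FXP_F$ commutes with every $h_i$: for $i\in F$ both products vanish, and for $i\notin F$
the projection $h_i$ commutes with $X$ and $P_F$. Write $N=\sum_\lambda\lambda N_\lambda$. The spectral projections $N_\lambda$ are polynomials in $N$, so they are local
and commute with all $h_i$.

If $N_\lambda\notin\I$, then $N_\lambda P_{F'}$ is a non-zero projection for every finite $F'$. Choose a state equal to $1$ on it and take a limit point as $F'\uparrow I$.
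The limit vanishes on all $h_i$, hence it is $\omega^\circ$, and $\omega^\circ(N_\lambda)=1$. This can happen for at most one $\lambda$, and it does happen for one because $1\notin\I$.
For this value $N-\lambda=\sum_{\lambda'\ne\lambda}(\lambda'-\lambda)N_{\lambda'}\in\I$. \hfill$\Box$

\section{Correlations of the charged operators.}
Here we prove Theorem \ref{thm:1} by showing that (a) implies (i) and (b) implies (ii). Both implications use the identity
\begin{equation}\label{unc}
Zu=0\quad\Longrightarrow\quad\|Z^*u\|^2=\langle u,[Z,Z^*]u\rangle,
\end{equation}
which is the case of equality in the uncertainty relation. The use of the uncertainty relation in place of the Bogoliubov inequality goes back to
Pitaevskii and Stringari \cite{PS}. The first implication does not need translation invariance.

\begin{proposition}\label{p:MW}
Let $\omega$ satisfy the Gauss law, where $J_{x,j}$ is supported in $x+\Lambda_r$ and $\|J_{x,j}\|\le K$ for some integer $r\ge1$ and $K>0$. Then $\omega$ is invariant, and {\rm(\ref{decay})} holds
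with $C=8(r+1)$ and with $\eta>0$ depending only on $q$, $r$, $K$ and $\|Q\|$.
\end{proposition}

We need two lemmas.

\begin{lemma}\label{l:neutral}
The Gauss law remains valid if each $J_{x,j}$ is replaced by its neutral component. This replacement increases neither the supports nor the norms.
\end{lemma}
\begin{proof}
Let $X\in\A$ and $X\Omega=0$. The operator $Z_\Lambda=\sum_{x\in\Lambda}Z_x$ differs from $Q_\Lambda$ by a scalar and by currents on the boundary of $\Lambda$.
Hence $\delta(X)=[Z_\Lambda,X]$ for a large box $\Lambda$, and $\delta(X)\Omega=0$. By induction $\delta^k(X)\Omega=0$ for all $k$. The neutral component of $X$ is a
linear combination of the $\delta^k(X)$, $k\ge0$, so it annihilates $\Omega$. It remains to take $X=Z_x$. The last assertion holds because the neutral component of an operator
supported in $\Lambda$ is its block diagonal part with respect to the eigenspaces of $Q_\Lambda$.
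\end{proof}

From now on the currents are neutral. For a finitely supported $f:\Z^2\to\mathbb{R}$ set $g(x,j)=f(x)-f(x+\ee_j)$ and
\[
Q_f=\sum_xf(x)Q_x,\qquad J_f=\sum_{x,j}g(x,j)J_{x,j},\qquad\mathcal{E}(f)=\sum_{x,j}g(x,j)^2 .
\]
Summation by parts in (\ref{Z}) gives
\begin{equation}\label{Zf}
Z_f:=\sum_xf(x)Z_x=Q_f-J_f-\sum_xf(x)\rho_x.
\end{equation}

\begin{lemma}\label{l:comm}
There is $C_0=C_0(r,K,\|Q\|)$ such that $\|[Z_f,Z_f^*]\|\le C_0\,\mathcal{E}(f)$.
\end{lemma}
\begin{proof}
By (\ref{Zf}), $[Z_f,Z_f^*]=[J_f,J_f^*]+[Q_f,J_f]-[Q_f,J_f^*]$. Put
\[
G_x=\sum_{|y-x|\le2r}\ \sum_{k=1}^2|g(y,k)|,\qquad M=\sum_{x,j}|g(x,j)|\,G_x .
\]
The Schwarz inequality gives $M\le2(4r+1)^2\mathcal{E}(f)$. The operators $J_{x,j}$ and $J_{y,k}^*$ commute if $|x-y|>2r$, so $\|[J_f,J_f^*]\|\le2K^2M$. Since $J_{x,j}$ is neutral,
\[
[Q_f,J_{x,j}]=\sum_{|y-x|\le r}(f(y)-f(x))\,[Q_y,J_{x,j}],
\]
and here $|f(y)-f(x)|\le G_x$. Thus $\|[Q_f,J_f]\|\le2(2r+1)^2\|Q\|KM$, and the same bound holds for $[Q_f,J_f^*]$.
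\end{proof}

\begin{proof}[Proof of Proposition \ref{p:MW}]
As is usual for power-law bounds in two dimensions (cf. \cite{McS,KT}, and \cite{MSX} for the use of successive annuli), we take $f$ with a logarithmic profile.
For integers $1\le a<b$ let
\[
f(x)=\frac1L\sum_{k=\max(a,|x|)}^{b-1}\frac1k,\qquad L=\sum_{k=a}^{b-1}\frac1k\ge\log\frac ba .
\]
Then $f=1$ on $\Lambda_a$, and $f(x)=0$ for $|x|\ge b$. There are $4(2k+1)\le12k$ edges leaving $\Lambda_k$, so
\begin{equation}\label{Ef}
\mathcal{E}(f)\le12/\log(b/a).
\end{equation}

Call a vector $u$ of the GNS space \emph{$b$-regular} if $Z_xu=0$ for all $|x|\le b$. Let $u$ be $b$-regular, let $A$ be as in (\ref{decay}), and assume that $a-r>\ell$. Define
\[
u'=-q^{-1}Z_f^*u.
\]
We claim that
\begin{equation}\label{step}
\|u'\|^2\le\frac{12\,C_0}{q^2\log(b/a)}\|u\|^2,\qquad\langle\Omega,Au\rangle=\langle\Omega,Au'\rangle,
\end{equation}
and that $u'$ is $(a-2r-2)$-regular.

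Since $Z_fu=0$, the first relation follows from (\ref{unc}), Lemma \ref{l:comm} and (\ref{Ef}). Next, $g(x,j)=0$ for $|x|<a$, so $J_f$ is supported in $\{|y|\ge a-r\}$.
Hence $J_f^*$ commutes with $A$, and $[Z_f^*,A]=[Q_f,A]=qA$. Using $Z_f\Omega=0$, we obtain
\[
q\langle\Omega,Au\rangle=\langle Z_f\Omega,Au\rangle-\langle\Omega,AZ_f^*u\rangle=q\langle\Omega,Au'\rangle ,
\]
which is the second relation. Finally, $u'=q^{-1}(Z_f-Z_f^*)u$, and by (\ref{Zf}) the operator $Z_f-Z_f^*$ equals $J_f^*-J_f$ plus a scalar. The support of $Z_x$ lies in $x+\Lambda_{r+1}$,
so this operator commutes with $Z_x$ for $|x|\le a-2r-2$. The claim is proved.

Choose an integer $\nu\ge3$ such that $12\,C_0/\log(\nu/2)\le q^2/4$, and set $R_k=(2r+2)\ell\,\nu^k$. Apply the claim with $b=R_k$ and $a=R_{k-1}+2r+2\le2R_{k-1}$.
It turns an $R_k$-regular vector into an $R_{k-1}$-regular one, reduces the norm by a factor of at least $2$, and preserves $\langle\Omega,Au\rangle$. Therefore
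\begin{equation}\label{iter}
|\langle\Omega,Au\rangle|\le2^{-k}\|A\|\,\|u\|\qquad\hbox{for every $R_k$-regular }u.
\end{equation}

Let $\eta=\log2/\log\nu<1$. If $R\ge2R_0$, then the vector $u=B\Omega$ is $(R-r-1)$-regular, and $R-r-1\ge R/2$. Taking in (\ref{iter}) the largest $k$ with $R_k\le R/2$, we get
\[
|\omega(AB)|\le2\,(2R_0/R)^\eta\|A\|\,\|B\|\le8(r+1)(\ell/R)^\eta\|A\|\,\|B\| .
\]
For $R<2R_0$ this bound is trivial. Taking $B=1$ and $R\to\infty$, we obtain $\omega(A)=0$ for all $A$ of non-zero charge, so $\omega$ is invariant.
\end{proof}

\begin{remark}\rm
Proposition \ref{p:MW} also covers states with no periodicity. Start from a product of eigenvectors of $Q$, which satisfies the Gauss law with zero currents, and apply
in a finite region a bounded number of layers of neutral invertible gates. Suppose that the gates act on boxes of bounded size and are uniformly bounded together with their inverses.
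Conjugation by one layer preserves the form (\ref{Z}). Indeed, for a gate $V$ on a box $X$ the operators $VQ_xV^{-1}-Q_x$, $x\in X$, sum to zero, so they are the divergence
of a current on a spanning tree of $X$. Thus (\ref{decay}) holds uniformly in the region. This includes every trajectory of a bounded number of rounds of symmetric weak measurements
whose Kraus operators obey these bounds.
\end{remark}

We turn to case (b). For $\Lambda=\Lambda_R$ and $t\in[0,1]$ consider the tilted state
\begin{equation}\label{tilt}
\omega_t(X)=\frac{\omega(e^{tQ_\Lambda}Xe^{tQ_\Lambda})}{\omega(e^{2tQ_\Lambda})},\qquad X\in\A.
\end{equation}

\begin{lemma}\label{l:var}
In case {\rm(b)} there is $c>0$ such that $\Var_{\omega_t}(Q_\Lambda)\ge c|\Lambda|$ for all $\omega\in\PP$, $t\in[0,1]$ and all large $R$. Consequently,
\begin{equation}\label{shift}
\omega_1(Q_\Lambda)-\omega_0(Q_\Lambda)\ge2c|\Lambda|.
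\end{equation}
\end{lemma}
\begin{proof}
Choose $n\ge c_1|\Lambda|$ translates $W_1,\dots,W_n$ of $W$ with disjoint supports inside $\Lambda$. By (\ref{W}), $W_k\Omega=0$ and $W_kQ_\Lambda\Omega=\Omega$. Set
\[
v=\frac{e^{tQ_\Lambda}\Omega}{\|e^{tQ_\Lambda}\Omega\|},\qquad Z=\sum_{k=1}^ne^{tQ_\Lambda}W_ke^{-tQ_\Lambda}.
\]
Then $Zv=0$ and $ZQ_\Lambda v=nv$. The terms of $Z$ have disjoint supports and uniformly bounded norms, so (\ref{unc}) gives $\|Z^*v\|^2\le Cn$. Hence
\[
n^2=\big|\big\langle Z^*v,(Q_\Lambda-\omega_t(Q_\Lambda))v\big\rangle\big|^2\le Cn\,\Var_{\omega_t}(Q_\Lambda).
\]
This proves the first assertion, and (\ref{shift}) follows from $\frac{d}{dt}\omega_t(Q_\Lambda)=2\Var_{\omega_t}(Q_\Lambda)$.
\end{proof}

In case (a), Proposition \ref{p:MW} gives (i). In case (b) we have $\omega(\delta(W))=-1$ for all $\omega\in\PP$, and Lemma \ref{l:var} with $t=0$ gives (ii).
Since $\PP$ is not empty, (i) and (ii) exclude each other. Theorem \ref{thm:1} is proved. We have also shown that (i) is equivalent to (a), and (ii) to (b).

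\section{Ground states of charge conserving Hamiltonians.}
In this section we prove Theorem \ref{thm:2}. Replacing $\Phi$ by $\Phi-\mu Q_0$, we can assume that $\mu=0$. The point is that the tilt (\ref{tilt}) of a ground state
costs only a boundary energy.

\begin{lemma}\label{l:energy}
Let $\omega$ be a ground state of $H$ and $\Lambda=\Lambda_R$. Then
\[
\omega_t(H_\Lambda)\le E_\Lambda(0)+CR,\qquad t\in[0,1].
\]
\end{lemma}
\begin{proof}
Let $\varphi$ be a normalized eigenvector of $H_\Lambda$ with eigenvalue $E_\Lambda(0)$, let $\{|k\rangle\}$ be an orthonormal basis of $(\C^d)^{\otimes\Lambda}$, and put
$L_k=|\varphi\rangle\langle k|$, $A=e^{tQ_\Lambda}$. Apply (\ref{gs}) to $L_kA$ and sum over $k$. Since $\sum_kL_k^*L_k=1$, we get
\begin{equation}\label{kraus}
0\le\omega\Big(A\sum_kL_k^*[H,L_k]\,A\Big)+\omega(A[H,A]).
\end{equation}
The terms of $H$ inside $\Lambda$ contribute $E_\Lambda(0)-H_\Lambda$ to $\sum_kL_k^*[H,L_k]$. Each of the $O(R)$ terms crossing the boundary contributes an operator of norm at most $2\|\Phi\|$,
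because the map $X\mapsto\sum_kL_k^*XL_k$ is unital and completely positive. Further,
\[
A[H,A]=A\sum_x\big(\tau_x(\Phi)-A\tau_x(\Phi)A^{-1}\big)A .
\]
Since $\Phi$ is neutral, only the terms crossing the boundary remain in this sum, and each of them has a bounded norm. Dividing (\ref{kraus}) by $\omega(A^2)$, we obtain the lemma.
\end{proof}

By Lemma \ref{l:energy} and the variational principle, for every real $s$
\[
E_\Lambda(s)\le\omega_t(H_\Lambda-sQ_\Lambda)\le E_\Lambda(0)+CR-s\,\omega_t(Q_\Lambda).
\]
Fix $t$ and let $m_t$ be any limit point of $\omega_t(Q_\Lambda)/|\Lambda|$ as $R\to\infty$. Then (\ref{eps}) yields $\varepsilon(s)\le\varepsilon(0)-sm_t$ for all $s$.
As $\varepsilon$ is differentiable at $0$, it follows that
\begin{equation}\label{dens}
\lim_{R\to\infty}\omega_t(Q_\Lambda)/|\Lambda|=-\varepsilon'(0),\qquad t\in[0,1].
\end{equation}
This contradicts (\ref{shift}). Hence a family containing a ground state cannot be in case (b). By Proposition \ref{p:alt} it is in case (a), and (i) holds.
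Theorem \ref{thm:2} is proved.

\section{The Heisenberg antiferromagnet.}
Let now $H$ be the Hamiltonian of Theorem \ref{thm:3} and $Q=S^3$. We use the Gaussian domination bound of \cite{DLS,KLS}. It states that on a torus with even sides,
for any real numbers $b_x$, the least eigenvalue of
\[
H+\sum_{\{x,y\}}\Big(\tfrac12(b_x+b_y)^2-(b_x+b_y)(S^3_x+S^3_y)\Big)
\]
is not smaller than that of $H$. Taking $b_x=\mu/8$, we get $\varepsilon(\mu)\ge\varepsilon(0)-\mu^2/16$. Since $\varepsilon$ is concave and even, we also have $\varepsilon(\mu)\le\varepsilon(0)$.
Thus $\varepsilon$ is differentiable at $0$, and $\varepsilon'(0)=0$.

The other ingredient is an infinite-volume version of the Perron--Frobenius argument of \cite{LM}. A configuration in a finite set is an assignment of eigenvalues of $S^3$ to its sites.

\begin{lemma}\label{l:pol}
Let $\overline\omega$ be a translation invariant ground state of $H$, and let $B$ be a square. Then at least one of the two fully polarized configurations in $B$ has positive probability
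in $\overline\omega$.
\end{lemma}
\begin{proof}
Denote the probabilities of configurations by $p$. Let $X$ be the rectangle formed by $B$ and an adjacent translate of $B$. Let $\sigma$ be a configuration in $X$ with $p(\sigma)>0$, and let $\sigma'$
be obtained from it by a move $S^+_xS^-_y$ along an edge of $X$. We show that $p(\sigma')>0$.

Assume that $p(\sigma')=0$. Let $H'$ be obtained from $H$ by changing the sign of all off-diagonal entries in the basis of configurations. These entries of $H'$ are non-positive, and the non-zero ones are at most $-1/2$.
The operators $H'_\Lambda$ and $H_\Lambda$ are unitarily equivalent, by a rotation of the odd sublattice about the third axis. For $\Lambda=\Lambda_R$ define a unit vector $\psi$ by $\psi(\xi)=\sqrt{p(\xi)}$,
where $\xi$ runs over the configurations in $\Lambda$. The $(\xi,\xi')$ entry of the density matrix of $\overline\omega$ has modulus at most $\psi(\xi)\psi(\xi')$. So Lemma \ref{l:energy} with $t=0$ gives
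\begin{equation}\label{trial}
\langle\psi,H'_\Lambda\psi\rangle\le\overline\omega(H_\Lambda)\le E_\Lambda(0)+CR .
\end{equation}
Let $M=|\sigma'\rangle\langle\sigma|$ act in $X\subset\Lambda$, and let $U=\exp\{s(M-M^*)\}$. We have $M^*\psi=0$, and $M\psi$ is a non-negative vector supported on configurations where $\psi$ vanishes.
Therefore $\langle M\psi,H'_\Lambda\psi\rangle\le-p(\sigma)/2$. The double commutator of $H'_\Lambda$ with $M-M^*$ is bounded uniformly in $R$. Hence, for a fixed small $s>0$,
\[
\langle\psi,(U^*H'_\Lambda U-H'_\Lambda)\psi\rangle\le-s\,p(\sigma)+Cs^2=:-\gamma<0.
\]
By translation invariance the same holds for every translate of $X$ in $\Lambda$. Apply these unitaries simultaneously on $c|\Lambda|$ translates, chosen so that no edge meets two of them.
The changes of the energy then add up, and (\ref{trial}) gives $E_\Lambda(0)\le E_\Lambda(0)+CR-c\gamma|\Lambda|$. This is false for large $R$, so $p(\sigma')>0$.

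All configurations in $X$ with the same total $S^3$ are connected by moves. Take one of positive probability. Since $|X|=2|B|$, there is a configuration with the same total in which
all spins of $B$ equal $S$ if the total is non-negative, and $-S$ otherwise. It has positive probability, which proves the lemma.
\end{proof}

Suppose that a ground state $\omega$ belongs to an admissible family. We work first on the lattice of blocks on which (A1) and (A2) hold, so that $Q_x$ is the total $S^3$ of a block.
By Section 4 the family is in case (a), and by Lemma \ref{l:neutral} the currents can be taken neutral. Summing $\omega(Z_x)=0$ over $\Lambda_R$, we get $\omega(Q_{\Lambda_R})=\rho|\Lambda_R|+O(R)$.
Then (\ref{dens}) shows that $\rho=0$.

Let $\Pi^\pm$ be the projections onto the two fully polarized configurations in $\Lambda_R$. They are spectral projections of $Q_{\Lambda_R}$, so they commute with the neutral operators $Z_x$
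for $x\in\Lambda'=\Lambda_{R-r-1}$. Hence $u=\Pi^\pm\Omega$ is annihilated by $\sum_{x\in\Lambda'}Z_x$. This sum differs from $Q_{\Lambda'}$ by $O(R)$ currents, and therefore
\[
S\,|\Lambda'|\,\|u\|\le\|Q_{\Lambda'}u\|\le CR\,\|u\| .
\]
For a large fixed $R$ this forces $u=0$, and the same is true for every translate of $\Lambda_R$ in the lattice of blocks.

Thus there is a square $B$ of the original lattice such that, in each translate of $B$, both fully polarized configurations have probability zero in $\omega$.
Let $\overline\omega$ be a limit point of the averages of $\omega\circ\tau_x$ over large boxes. It is translation invariant, satisfies (\ref{gs}), and gives probability zero to both configurations in $B$.
This contradicts Lemma \ref{l:pol} and completes the proof of Theorem \ref{thm:3}.

\end{document}
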